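\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}

\title[Nonexistence]{Nonexistence of conformal metrics with constant $Q$-curvature on manifolds of positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Yamabe problem for $Q$-curvature has a negative answer on closed manifolds with positive Yamabe constant, in every dimension $n\ge5$, and that positive curvature does not help. Any metric with positive Yamabe constant can be changed in an arbitrarily small ball so that no conformal metric has constant $Q$-curvature, or even $Q$-curvature that is constant up to a prescribed factor. The change is small in $C^{1,\alpha}$ and lowers the curvature operator by arbitrarily little. Among the examples are real analytic convex hypersurfaces close to the round sphere.
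\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a connected Riemannian manifold of dimension $n\ge5$ with scalar curvature $R$, and put $J=\frac{R}{2(n-1)}$ and $A=\frac1{n-2}(\Ric-Jg)$. The $Q$-curvature is
\begin{equation}
Q[g]=\frac{n-4}2\Big(-\Delta J-2|A|^2+\frac n2J^2\Big),
\end{equation}
and the Paneitz--Branson operator (\cite{P}, \cite{Br}) is
\begin{equation}
P[g]u=\Delta^2u-\operatorname{div}(T\,du)+Q[g]u,\qquad T=(n-2)Jg-4A.
\end{equation}
A conformal metric $g_u=u^{\frac4{n-4}}g$, with $u>0$, satisfies
\begin{equation}\label{PB}
P[g]u=Q[g_u]\,u^p,\qquad p=\frac{n+4}{n-4}.
\end{equation}
By the solution of the Yamabe problem, completed in \cite{Au} and \cite{Sc}, every conformal class on a closed manifold contains a metric of constant scalar curvature. The Yamabe problem for $Q$-curvature asks whether it also contains a metric of constant $Q$-curvature.

The progress on this problem has been made mostly under the assumption that the Yamabe constant is positive. Qing and Raske \cite{QR1}, \cite{QR2} treated locally conformally flat manifolds with Poincar\'e exponent less than $\frac{n-4}2$, for which they obtained positivity, compactness and existence of solutions. Gursky and Malchiodi \cite{GM} proved existence when $R\ge0$, $Q\ge0$ and $Q\not\equiv0$, and Hang and Yang \cite{HY1}, \cite{HY2} replaced the condition $R\ge0$ by positivity of the Yamabe constant. By the work of Gursky, Hang and Lin \cite{GHL} for $n\ge6$ and of Li \cite{Li} for $n\ge5$, it is enough that the Yamabe constant and the operator $P[g]$ are both positive. See \cite{H} for the possible signs of $Q$ in a class with positive Yamabe constant, and \cite{LX}, \cite{GKW}, \cite{WZ} for compactness.

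These works leave open the case in which the Yamabe constant is positive and $P[g]$ has a negative eigenvalue. The equation to solve is then $P[g]u=-u^p$. For the scalar curvature the negative case is the easy one, and in a negative class one can even prescribe any negative function \cite{KW}. Here too a nontrivial solution is easily found by minimization, but nothing forces it to be positive. In this note we show that there may be no positive solution at all.

There are two ingredients. The first is that an oscillation of the metric can subtract a prescribed nonnegative potential from $P[g]$, with almost no loss in any lower bound on the curvature. We fix $\alpha\in(0,1)$. We write $\Rm[g']\ge\Rm[g]-\delta$ if the curvature tensors, viewed as quadratic forms on $2$-vectors, satisfy $\Rm[g'](\sigma,\sigma)\ge\Rm[g](\sigma,\sigma)-\delta|\sigma|_g^2$ for all $\sigma$.

\begin{theorem}\label{T1}
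Let $(M^n,g)$ be closed, $n\ge5$, let $a\ge0$ be a smooth function with compact support in a coordinate ball, and let $\delta>0$. Then for small $\ep>0$ there are smooth metrics $g_\ep$ and $\tilde g_\ep\in[g_\ep]$, equal to $g$ outside $\supp a$ and converging to $g$ in $C^{1,\alpha}$ as $\ep\to0$, such that $\Rm[g_\ep]\ge\Rm[g]-\delta$ and
\[
P[\tilde g_\ep]\longrightarrow P[g]-a^2
\]
in the norm of operators from $W^{2,q}$ to $W^{-2,q}$, for every $1<q<\infty$.
\end{theorem}

The second is a test function.

\begin{lemma}\label{L2}
Every ball in a Riemannian manifold of dimension $n\ge5$ contains a finite disjoint union $\Sigma$ of closed $(n-1)$-discs and supports a $C^2$ function $\varphi_0\ge0$, not identically zero, with the following properties. It has compact support and vanishes on $\Sigma$, and away from $\Sigma$ it is smooth and satisfies $P[g]\varphi_0\ge0$.
\end{lemma}

We concentrate the potential of Theorem \ref{T1} near $\Sigma$ and pair \eqref{PB} with a modification of $\varphi_0$. If $Q[g_u]$ is comparable to a negative constant, this forces $u^p$ to concentrate on a layer which is thinner than the energy estimate allows. The argument uses no boundary condition, so the resulting obstruction is local.

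Given $\Lambda\ge1$, we call a function $Q$ \emph{$\Lambda$-pinched} if $\sup|Q|\le\Lambda\inf|Q|$. All constants, including zero, are $\Lambda$-pinched.

\begin{theorem}\label{T3}
Let $B$ be a ball in any Riemannian manifold $(M^n,g)$ with $n\ge5$, and let $\Lambda\ge1$ and $\delta>0$. Then there is a smooth metric $g'$, equal to $g$ outside a compact subset of $B$, with
\begin{equation}\label{close}
\|g'-g\|_{C^{1,\alpha}}<\delta,\qquad \Rm[g']\ge\Rm[g]-\delta,
\end{equation}
such that no metric on $B$ conformal to $g'$ has nonpositive $\Lambda$-pinched $Q$-curvature.
\end{theorem}

On a closed manifold with positive Yamabe constant the same test function rules out positive $Q$-curvature as well. This gives our main theorem.

\begin{theorem}\label{T4}
Let $(M^n,g)$ be a closed manifold of dimension $n\ge5$ with positive Yamabe constant, let $B\subset M$ be a ball, and let $\Lambda\ge1$ and $\delta>0$. Then there is a smooth metric $g'$ with positive Yamabe constant, equal to $g$ outside $B$ and satisfying \eqref{close}, such that no metric conformal to $g'$ has $\Lambda$-pinched $Q$-curvature. In particular, $[g']$ contains no metric of constant $Q$-curvature. The same nonexistence holds for every smooth metric in a $C^4$-neighborhood of $g'$.
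\end{theorem}

Thus, if a closed manifold of dimension at least five has a metric of positive scalar curvature, Ricci curvature, sectional curvature or curvature operator, then it has a nonempty open set of such metrics for which the Yamabe problem for $Q$-curvature has no solution. The examples can be chosen to be hypersurfaces.

\begin{corollary}\label{C5}
Let $n\ge5$, $\Lambda\ge1$ and $0<\delta<1$. There is a closed real analytic hypersurface in $\R^{n+1}$, $\delta$-close to the unit sphere in $C^{1,\alpha}$ and with all principal curvatures at least $1-\delta$, whose induced metric is not conformal to any metric with $\Lambda$-pinched $Q$-curvature.
\end{corollary}

In Theorem \ref{T4} one cannot replace $C^{1,\alpha}$ by $C^2$. Indeed, positivity of $P[g]$ and of the Yamabe constant is a $C^2$-open condition, by \eqref{form} below, and it implies existence by \cite{Li} and \cite{GM}. Also, our examples on the sphere do have conformal metrics with $Q<0$ (Remark \ref{neg}), so it is the pinching of $Q$ that is obstructed, and not its sign. The construction uses the Weyl tensor, so it says nothing about locally conformally flat classes. We do not know whether the word ``nonpositive'' can be dropped from Theorem \ref{T3} when $\Lambda=1$.

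That rapid oscillations of a metric leave a quadratic term in the limit of its curvature is familiar from general relativity \cite{Bu}; for related ways to lower the scalar curvature see \cite{Lo} and \cite{W}. Pairing a curvature equation with a fixed function goes back to Kazdan and Warner \cite{KW}, and Gover \cite{Go} used kernel elements in this way for the $Q$-curvature. Lemma \ref{L2} is akin to Duffin's discovery \cite{D} that the clamped plate on a strip does not preserve positivity.

In Section 2 we study oscillating metrics and prove Theorem \ref{T1}. In Section 3 we construct the test functions and prove Lemma \ref{L2}. In Section 4 we prove an $L^p$ estimate and deduce the remaining statements.

\section{Paneitz--Branson operators of oscillating metrics}

In this section $M$ is closed. We use the bilinear form of $P[g]$, written so that the curvature is not differentiated:
\begin{equation}\label{form}
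E[g](u,v)=\int\Big\{\Delta u\,\Delta v+T(du,dv)+\frac{n-4}2\Big(-J\Delta(uv)+\big(\tfrac n2J^2-2|A|^2\big)uv\Big)\Big\}dv_g .
\end{equation}

\begin{lemma}\label{conv}
Suppose that $h_\ep\to g$ in $C^1$, that $J[h_\ep]\to J[g]$ uniformly, and that the tensors $A[h_\ep]$ are uniformly bounded, with
\[
A[h_\ep]\rightharpoonup A[g],\qquad (n-4)|A[h_\ep]|^2\rightharpoonup(n-4)|A[g]|^2+V
\]
weakly-$*$ in $L^\infty$. Then, for $1<q<\infty$ and $q'=\frac q{q-1}$,
\begin{equation}\label{normconv}
\Big|E[h_\ep](u,v)-E[g](u,v)+\int Vuv\,dv_g\Big|\le o(1)\,\|u\|_{W^{2,q}}\|v\|_{W^{2,q'}},
\end{equation}
where $o(1)$ does not depend on $u$ and $v$.
\end{lemma}

\begin{proof}
Each term in \eqref{form} contains at most two derivatives of $u$ and at most two of $v$. The coefficients converge uniformly, except in the terms $-4A(du,dv)$ and $-(n-4)|A|^2uv$. As $u$ and $v$ range over the unit balls of $W^{2,q}$ and $W^{2,q'}$, the products $du\otimes dv$ and $uv$ stay in compact subsets of $L^1$, by Rellich's theorem. A bounded weakly-$*$ convergent family in $L^\infty$ converges uniformly on compact subsets of $L^1$, and \eqref{normconv} follows.
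\end{proof}

Let $f$ be a smooth function with $df\ne0$ on a coordinate ball, and put $\nu=df/|df|$. Let $\Theta$ be a smooth symmetric $2$-tensor with compact support in this ball. We decompose its restriction to $\nu^\perp$, extended by zero in the direction $\nu$, as
\[
\Theta|_{\nu^\perp}=\Theta_0+\beta\,(g-\nu\otimes\nu),\qquad \operatorname{tr}\Theta_0=0 .
\]
Let $G$ be a smooth function of period $1$ with $\int_0^1G=0$ and $\int_0^1G^2=1$, and let $F$ be periodic with $F''=G$. For symmetric $2$-tensors we use the product
\[
(h\wedge k)_{ijlm}=h_{il}k_{jm}+h_{jm}k_{il}-h_{im}k_{jl}-h_{jl}k_{im},
\]
so that $\Rm=\frac12g\wedge g$ on the unit sphere.

We call a family of smooth metrics $g_\ep$ a \emph{wave with amplitude $\Theta$} if $g_\ep=g$ outside $\supp\Theta$, $g_\ep\to g$ in $C^1$, and
\begin{equation}\label{wave}
\Rm[g_\ep]=\Rm[g]+G(f/\ep)\,(\nu\otimes\nu)\wedge\Theta+o(1)
\end{equation}
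uniformly as $\ep\to0$. To a wave we associate the conformal metrics and the \emph{potential}
\begin{equation}\label{pot}
\tilde g_\ep=e^{2w_\ep}g_\ep,\quad w_\ep=\ep^2\beta\,|df|^{-2}F(f/\ep),\qquad V=\frac{n-4}{(n-2)^2}|\Theta_0|^2 .
\end{equation}

\begin{lemma}\label{wavelem}
The metrics $h_\ep=\tilde g_\ep$ and the function $V$ in \eqref{pot} satisfy the assumptions of Lemma \ref{conv}.
\end{lemma}

\begin{proof}
The Ricci contraction of $(\nu\otimes\nu)\wedge\Theta$ is $\Theta_0+\beta g+(n-2)\beta\,\nu\otimes\nu$. We have $w_\ep\to0$ in $C^1$ and $\nabla^2w_\ep=\beta\,G(f/\ep)\,\nu\otimes\nu+O(\ep)$. Hence
\[
\Ric[\tilde g_\ep]=\Ric[g_\ep]-(n-2)\nabla^2w_\ep-(\Delta w_\ep)g+o(1)=\Ric[g]+G(f/\ep)\Theta_0+o(1).
\]
Since $\Theta_0$ is trace-free, $J[\tilde g_\ep]\to J[g]$ uniformly and
\[
A[\tilde g_\ep]=A[g]+\frac{G(f/\ep)}{n-2}\Theta_0+o(1).
\]
It remains to note that $G(f/\ep)\rightharpoonup0$ and $G(f/\ep)^2\rightharpoonup1$ on the ball, because $df\ne0$ there.
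\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $f$ be a coordinate function and let $e$ be a unit $1$-form on the ball, orthogonal to $\nu$. Put
\[
\Theta=\Big(\frac{(n-1)(n-2)}{n-4}\Big)^{1/2}a\;e\otimes e,\qquad g_\ep=g-2\ep^2|df|^{-2}F(f/\ep)\,\Theta .
\]
Then $g_\ep-g$ and $\tilde g_\ep-g$ are $O(\ep^{1-\alpha})$ in $C^{1,\alpha}$. In coordinates,
\[
\Rm_{ijlm}=-\tfrac12\big(\partial_i\partial_lg_{jm}+\partial_j\partial_mg_{il}-\partial_i\partial_mg_{jl}-\partial_j\partial_lg_{im}\big)+(\text{terms in }g,\ \partial g),
\]
so \eqref{wave} holds. Since $|(e\otimes e)_0|^2=\frac{n-2}{n-1}$, the potential of this wave is $a^2$.

Let $\rho_\ep=dv_{\tilde g_\ep}/dv_g$. Lemmas \ref{conv} and \ref{wavelem} say that $\rho_\ep P[\tilde g_\ep]\to P[g]-a^2$ in operator norm. The factor $\rho_\ep$ can be removed. Indeed, $\rho_\ep^{-1}-1$ is not small in $C^2$, so we first adjust the conformal gauge and the coordinates as follows. Replace the tensor $\Theta$ in the formula for $g_\ep$ by
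\[
\Theta+\gamma\,\nu\otimes\nu,\qquad \gamma=n\beta-\operatorname{tr}\Theta=\beta .
\]
This changes neither $(\nu\otimes\nu)\wedge\Theta$ nor $\beta$, $\Theta_0$ and the support. The new amplitude has trace $n\beta$, so the terms of order $\ep^2$ in $\rho_\ep$ cancel, and $\rho_\ep\to1$ in $C^2$. With this choice $P[\tilde g_\ep]\to P[g]-a^2$ in operator norm.

Finally, $(\nu\otimes\nu)\wedge(e\otimes e)$ is the square of the $2$-form $\nu\wedge e$, hence a nonnegative quadratic form on $2$-vectors. We can choose $G$ with $\min G$ as close to $0$ as we like: take a nonnegative periodic bump function whose support has small measure, subtract its mean, and normalize in $L^2$. For such a $G$ and small $\ep$, \eqref{wave} gives $\Rm[g_\ep]\ge\Rm[g]-\delta$.
\end{proof}

We will also need to carry pointwise inequalities from $P[g]-V$ over to $P[\tilde g_\ep]$.

\begin{corollary}\label{corr}
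Let $g_\ep$ be a wave with amplitude $\Theta$ and potential $V$, let $U$ be a neighborhood of $\supp\Theta$, and let $\varphi\in C^\infty(M)$. Then there are smooth functions $\varphi_\ep$, equal to $\varphi$ outside a compact subset of $U$, such that
\[
\varphi_\ep\to\varphi\quad\text{and}\quad P[\tilde g_\ep]\varphi_\ep\to(P[g]-V)\varphi\qquad\text{uniformly on }M.
\]
\end{corollary}

\begin{proof}
Fix $q>n$ and a constant $\mu$ for which $P[g]-V+\mu:W^{2,q}\to W^{-2,q}$ is invertible. Let $\rho_\ep=dv_{\tilde g_\ep}/dv_g$, which tends to $1$ uniformly. By \eqref{normconv}, the operator $\rho_\ep P[\tilde g_\ep]+\mu$ is invertible for small $\ep$, and the solutions of
\[
(\rho_\ep P[\tilde g_\ep]+\mu)\psi_\ep=(P[g]-V+\mu)\varphi
\]
converge to $\varphi$ in $W^{2,q}$, hence uniformly. They are smooth by elliptic regularity, and the equation shows that $P[\tilde g_\ep]\psi_\ep\to(P[g]-V)\varphi$ uniformly. Outside $\supp\Theta$ we have $(P[g]+\mu)(\psi_\ep-\varphi)=0$, so there $\psi_\ep\to\varphi$ in $C^\infty_{\rm loc}$. Take $\varphi_\ep=\varphi+\zeta(\psi_\ep-\varphi)$, where $\zeta\in C_c^\infty(U)$ equals $1$ near $\supp\Theta$.
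\end{proof}

\section{Test functions}

We first work on $\R\times\R^{n-1}$, with coordinates $(x,y)$ and the flat metric $g_0$. Let $d=\operatorname{dist}(x,\Z)$. For a large number $N$, to be fixed in the next proof, we write
\[
Y(r)=\{|y|\le rN\},\qquad \Sigma=\{d=0\}\cap Y(1),\qquad |\varphi|_4=\sum_{i=0}^4|\partial^i\varphi| .
\]

\begin{lemma}\label{flat}
There are constants $N,c,C>0$ and a $C^2$ function $\varphi_0\ge0$, of period $1$ in $x$, supported in $Y(2)$ and smooth away from $\Sigma$, such that
\begin{align}
c\,d^2\le\varphi_0\le C d^2&\qquad\text{on }Y(1.5),\label{f1}\\
\Delta^2\varphi_0\ge c&\qquad\text{on }Y(1.5)\setminus\Sigma,\label{f2}\\
\Delta^2\varphi_0\ge c\,|\varphi_0|_4&\qquad\text{everywhere away from }\Sigma.\label{f3}
\end{align}
\end{lemma}

\begin{proof}
Consider a function $b=e^{-\psi(y)}$ and put $t=|\partial\psi|^2$. Suppose that, for some $\tau\le1$,
\begin{equation}\label{slow}
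|\partial^i\psi|\le\tau(1+t)^{i/2},\qquad i=2,3,4.
\end{equation}
Then $|\partial^ib|\le C(1+t)^{i/2}b$ for $i\le4$, and for any function $\Phi(x)$,
\begin{equation}\label{bracket}
\frac{\Delta^2(\Phi b)}{b}=\Phi''''+2\Phi''t+\Phi t^2+O(\tau)\big(|\Phi''|(1+t)+|\Phi|(1+t)^2\big).
\end{equation}
The constants here depend only on $n$. We apply this twice.

First let $\sigma_1=1-|y|^2/N^2$, and let $b_1=e^{-N/\sigma_1}$ for $|y|<N$, extended by zero. For $\psi=N/\sigma_1$ we have $|\partial\psi|=2|y|N^{-1}\sigma_1^{-2}$, so $1+t\ge c\,\sigma_1^{-4}$, while $|\partial^i\psi|\le CN^{1-i}\sigma_1^{-i-1}$. Thus \eqref{slow} holds with $\tau=C/N$. Let
\[
z=d(1-d),\qquad \Phi=z^2=d^2-2d^3+d^4 .
\]
The function $\Phi$ is $C^2$, and it equals $x^2(1-x)^2$ on $[0,1]$. Away from the integers, $\Phi''=2-12z$ and $\Phi''''=24$. Since $0\le z\le\frac14$, we have $4t\ge\frac t4+15zt$, and therefore
\[
\Phi''''+2\Phi''t+\Phi t^2=24+4t-24zt+(zt)^2\ge\frac t4+\big(24-9zt+(zt)^2\big).
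\]
As $9^2<4\cdot24$, this is at least $c(1+t+z^2t^2)$. The error in \eqref{bracket} is $O(\tau)(1+t+z^2t^2)$. Hence, for large $N$,
\begin{equation}\label{inner}
\Delta^2(\Phi b_1)\ge c\,b_1\qquad\text{away from }\Sigma .
\end{equation}

Next let $\sigma_2=1-|y|^2/(2N)^2$, and let $b_2=e^{-N^2/\sigma_2}$ for $|y|<2N$, extended by zero. For $\psi=N^2/\sigma_2$ and $N/2\le|y|<2N$ we have $|\partial\psi|\ge\frac N4\sigma_2^{-2}$ and $|\partial^i\psi|\le CN^{2-i}\sigma_2^{-i-1}$. In this region, therefore, $t\ge N^2/16$ and \eqref{slow} holds with $\tau=C/N^2$. Let $S=\sin^2\pi x$. Then $S''=2\pi^2(1-2S)$ and $|S''''|\le8\pi^4$, so
\[
S''''+2S''t+St^2\ge-8\pi^4+4\pi^2t+St(t-8\pi^2).
\]
For large $N$, \eqref{bracket} now gives $\Delta^2(Sb_2)\ge\frac12(t+St^2)b_2$. On the other hand $|S'|\le2\pi S^{1/2}$, so
\[
|Sb_2|_4\le C\big(St^2+S^{1/2}t^{3/2}+t\big)b_2\le C(t+St^2)b_2 .
\]
Hence
\begin{equation}\label{outer}
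\Delta^2(Sb_2)\ge c\big(b_2+|Sb_2|_4\big)\qquad\text{for }|y|\ge N/2 .
\end{equation}

We fix $N$ so that \eqref{inner} and \eqref{outer} hold, and put
\begin{equation}\label{phi0}
\varphi_0=Sb_2+K\Phi b_1 .
\end{equation}
By \eqref{inner} we can choose the constant $K$ so that $\Delta^2\varphi_0\ge1$ on $Y(\frac12)\setminus\Sigma$. On the rest of $Y(1.5)\setminus\Sigma$, \eqref{f2} follows from \eqref{inner} and \eqref{outer}. Since $|\varphi_0|_4$ is bounded away from $\Sigma$, \eqref{f2} gives \eqref{f3} in $Y(1.5)$. Outside $Y(1.5)$ we have $b_1=0$, and \eqref{f3} follows from \eqref{outer}. Finally, \eqref{f1} is clear from \eqref{phi0}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L2}]
For a large integer $m$, consider the solid torus
\[
Z=(\R/m\Z)\times\{|y|<3N\}.
\]
With $L=m/2\pi$, the map
\[
(x,y)\mapsto\big((L+y_1)\cos(x/L),\ (L+y_1)\sin(x/L),\ y_2,\dots,y_{n-1}\big)
\]
embeds $\overline Z$ in $\R^n$, and the induced metric is $(1+y_1/L)^2dx^2+|dy|^2$. We shrink the image by a small factor $r$ and place it in the given ball by normal coordinates. Taking first $m$ large and then $r$ small, we make $r^{-2}g$ as close to $g_0$ in $C^4(\overline Z)$ as we wish. The coefficients of $P[r^{-2}g]-\Delta_{g_0}^2$ are then uniformly small, and \eqref{f3} gives
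\begin{equation}\label{curved}
P[r^{-2}g]\varphi_0\ge\tfrac12\Delta_{g_0}^2\varphi_0\ge0\qquad\text{on }Z\setminus\Sigma .
\end{equation}
Since $P[r^{-2}g]=r^4P[g]$, the lemma follows.
\end{proof}

From now on we replace $g$ by $r^{-2}g$; in our theorems this only changes the value of $\delta$. We regard $Y(r)$ and $\Sigma$ as subsets of $Z$. We may assume that
\begin{equation}\label{near}
\tfrac23g_0\le g\le\tfrac32g_0,\qquad|\partial g|\le\tfrac12\qquad\text{on }Z .
\end{equation}
We now introduce a small parameter $\omega>0$. \emph{In the rest of the note, $c$ and $C$ denote positive constants which may depend on $(Z,g)$, but not on $\omega$, $\ep$ or $\Lambda$.}

The distribution $P[g]\varphi_0$ has a negative part on $\Sigma$. We compensate for it by making the test function slightly negative near $\Sigma$ and placing a large potential there.

\begin{lemma}\label{test}
For every small $\omega$ there are $\varphi\in C_c^\infty(Z)$ and a smooth function $a\ge0$ such that $V=a^2$ satisfies
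\begin{gather}
V\le\omega^{-3},\qquad\supp V\subset\{d\le2\omega\}\cap Y(1.1),\label{t1}\\
(P[g]-V)\varphi\ge c\ \text{ on }Y(1.5),\qquad P[g]\varphi\ge c\,|\varphi|_4\ \text{ outside }Y(1.3),\label{t2}\\
\varphi\ge c\,d^2\,\mathbf 1_{Y(1.5)}-C\omega^2\,\mathbf 1_{Y(1.3)} .\label{t3}
\end{gather}
\end{lemma}

\begin{proof}
Let $k$ be a smooth even function on $\R$ with $k(x)=|x|^3$ for $|x|\ge1$, and put
\[
\Phi_\omega=d^2-2\omega^3k(d/\omega)+d^4,\qquad\varphi_1=Sb_2+K\Phi_\omega b_1 .
\]
Then $\varphi_1$ is smooth, and it agrees with $\varphi_0$ outside $D=\{d\le\omega\}\cap Y(1)$. On $D$ we have $|\varphi_1-\varphi_0|\le C\omega^3$ and $|\varphi_1|_4\le C/\omega$. Hence there is $C_1$, independent of $\omega$, such that
\[
\varphi_1\le C_1\omega^2\ \text{ on }\{d\le2\omega\}\cap Y(1.1),\qquad P[g]\varphi_1\ge-C_1/\omega\ \text{ on }D .
\]
Let $a$ be a smooth function with $0\le a\le\omega^{-3/2}$, equal to $\omega^{-3/2}$ on $D$ and supported in $\{d\le2\omega\}\cap Y(1.1)$. Let $\zeta(y)$ be a fixed cutoff function with values in $[0,1]$, equal to $1$ on $Y(1.2)$ and supported in $Y(1.3)$. Define
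\[
\varphi=\varphi_1-(2C_1+1)\,\omega^2\zeta .
\]
Then \eqref{t1} holds, and \eqref{t3} follows from \eqref{f1}.

On $\supp V$ we have $\varphi\le-(C_1+1)\omega^2$. Thus $-V\varphi\ge0$ everywhere, and $-V\varphi\ge(C_1+1)/\omega$ on $D$. It follows that
\[
(P[g]-V)\varphi\ge\omega^{-1}-C\omega^2\ \text{ on }D,\qquad (P[g]-V)\varphi\ge P[g]\varphi_0-C\omega^2\ \text{ outside }D .
\]
Outside $Y(1.3)$ we have $\varphi=\varphi_0$. Now \eqref{t2} follows from \eqref{curved}, \eqref{f2} and \eqref{f3}.
\end{proof}

\section{$L^p$ estimates and the proof of the main theorem}

By \eqref{t3}, $\varphi$ can be negative only where $d\le C\omega$. We now show that a positive function with $Pu\le0$ cannot concentrate on a layer much thinner than
\[
\ell=\omega^{2/3},
\]
which is far larger than $\omega$. Norms, and integrals without a volume element, refer to $g_0$. We consider smooth metrics $h$ on $Z$ such that
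\begin{gather}
\tfrac12g_0\le h\le2g_0,\qquad|\partial h|\le1,\label{H1}\\
E[h](v,v)\ge c_0\|v\|_{H^2}^2-C_0\,\ell^{-4}\|v\|_{L^2}^2\qquad\text{for all }v\in C_c^\infty(Z),\label{H2}
\end{gather}
where $c_0$ and $C_0$ are the constants of the next lemma.

\begin{lemma}\label{garding}
There are $c_0,C_0>0$ such that, for all small $\omega$ and all $v\in C_c^\infty(Z)$, the potential $V$ of Lemma \ref{test} satisfies
\[
E[g](v,v)-\int Vv^2\,dv_g\ge3c_0\|v\|_{H^2}^2-C_0\,\ell^{-4}\|v\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
By G\aa rding's inequality, $E[g](v,v)\ge4c_0\|v\|^2_{H^2}-C\|v\|_{L^2}^2$ for some $c_0>0$. On an interval $I$ of length $\lambda$ one has
\[
\sup_Iv^2\le C\Big(\lambda^3\int_Iv_{xx}^2\,dx+\lambda^{-1}\int_Iv^2\,dx\Big).
\]
We apply this, for each $y$, to intervals centered at the integers, with $4\omega<\lambda<1$. By \eqref{t1},
\[
\int Vv^2\,dv_g\le C\omega^{-2}\big(\lambda^3\|v\|_{H^2}^2+\lambda^{-1}\|v\|_{L^2}^2\big).
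\]
Since $\omega^{-2}=\ell^{-3}$, it suffices to take $\lambda=\kappa\ell$ with a small fixed $\kappa>0$.
\end{proof}

\begin{lemma}\label{Lp}
Suppose that $\omega$ is small, that $h$ satisfies \eqref{H1} and \eqref{H2}, and that $u$ is a smooth positive function on $Z$ with $P[h]u\le0$. Then
\begin{equation}\label{noncon}
\int_{Y(1.3)}u^p\le C\ell^{-2}\int_{Y(1.5)}d^2u^p,
\end{equation}
where $C$ does not depend on $h$, $u$ or $\omega$.
\end{lemma}

\begin{proof}
Take a flat ball of radius $2\ell$ centered in $Y(1.3)$. It lies in $Y(1.5)$. We dilate the coordinates and the metric by the factor $1/\ell$, so that this ball becomes $B_2$. Then \eqref{H1} still holds, and \eqref{H2} gives
\begin{equation}\label{scaled}
\|v\|_{H^2}^2\le C\big(E[h](v,v)+\|v\|_{L^2}^2\big)\qquad\text{for }v\in C_c^\infty(B_2).
\end{equation}

Let $1\le r<r'\le2$, and let $\eta\in C_c^\infty(B_{r'})$ be equal to $1$ on $B_r$, with $|\partial^i\eta|\le C(r'-r)^{-i}$ for $i\le2$. We have $E[h](u,\eta^2u)=\int\eta^2u\,P[h]u\,dv_h\le0$. A direct computation from \eqref{form} gives
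\begin{multline*}
E[h](\eta u,\eta u)-E[h](u,\eta^2u)\\
=\int\Big\{\big(2\langle\nabla\eta,\nabla u\rangle+u\Delta\eta\big)^2-2|\nabla\eta|^2u\Delta u+T(d\eta,d\eta)u^2\Big\}dv_h,
\end{multline*}
where all quantities refer to $h$. The tensor $T$ is not bounded independently of $\omega$. However, its components, multiplied by the volume density, are sums of terms $\gamma_1(h)\,\partial^2h$ and $\gamma_2(h)\,\partial h\,\partial h$, with universal smooth functions $\gamma_1,\gamma_2$. After one integration by parts, \eqref{H1} therefore bounds the last term by
\[
C\int\big(|\partial\eta||\partial^2\eta|\,u^2+|\partial\eta|^2u|\partial u|+|\partial\eta|^2u^2\big).
\]
Using \eqref{scaled} and the interpolation inequality $\|u\|_{H^1}^2\le C\|u\|_{L^2}\|u\|_{H^2}$ on $B_{r'}$, we obtain
\[
\|u\|^2_{H^2(B_r)}\le C(r'-r)^{-4}\|u\|_{L^2(B_{r'})}\|u\|_{H^2(B_{r'})}.
\]

Let $s=\frac14$. The H\"older and Sobolev inequalities give $\|u\|_{L^2}\le C\|u\|_{H^2}^{1-\theta}\|u\|_{L^s}^\theta$ on $B_{r'}$, for some $\theta=\theta(n)\in(0,1)$. By Young's inequality,
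\[
\|u\|_{H^2(B_r)}\le\tfrac12\|u\|_{H^2(B_{r'})}+C(r'-r)^{-4/\theta}\|u\|_{L^s(B_2)} .
\]
The standard iteration lemma \cite[Chapter V, Lemma 3.1]{Gi} removes the first term on the right. Since $p<\frac{2n}{n-4}$, we conclude that
\[
\|u\|_{L^p(B_1)}\le C\|u\|_{H^2(B_1)}\le C\|u\|_{L^s(B_2)} .
\]

In the dilated coordinates the distance to the hypersurface $\{d=0\}$ is $d/\ell$. By H\"older's inequality,
\[
\int_{B_2}u^s\le\Big(\int_{B_2}(d/\ell)^2u^p\Big)^{s/p}\Big(\int_{B_2}(d/\ell)^{-\frac{2s}{p-s}}\Big)^{1-s/p}.
\]
The last integral is bounded, because $\frac{2s}{p-s}<\frac23$. In the original coordinates we have thus shown that
\[
\int_{B_\ell}u^p\le C\ell^{-2}\int_{B_{2\ell}}d^2u^p .
\]
Summing over a cover of $Y(1.3)$ by such balls $B_\ell$, whose doubles have bounded overlap, gives \eqref{noncon}.
\end{proof}

We can now state the obstruction. In order to use Section 2 when $M$ is not closed, we regard a neighborhood of $\overline Z$ as an open subset of a closed manifold. This is possible because $\overline Z$ lies in a coordinate ball.

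\begin{theorem}\label{obs}
Given $\Lambda\ge1$, fix $\omega$ sufficiently small and let $V$ be as in Lemma \ref{test}. Let $g_\ep$ be any wave with potential $V$ and amplitude supported in $Y(1.1)$. If $\ep$ is small and $h$ is a smooth metric sufficiently close to $g_\ep$ in $C^4(\overline Z)$, then:
\begin{enumerate}
\item[(a)] there is $\hat\varphi\in C_c^\infty(Z)$ with $P[h]\hat\varphi\ge0$ and $P[h]\hat\varphi\not\equiv0$;
\item[(b)] no metric on $Z$ conformal to $h$ has nonpositive $\Lambda$-pinched $Q$-curvature.
\end{enumerate}
\end{theorem}

\begin{proof}
Both conclusions are conformally invariant, so we may consider metrics $h$ close to $\tilde g_\ep$ instead. Apply Corollary \ref{corr} to the function $\varphi$ of Lemma \ref{test}, with $U$ the interior of $Y(1.3)$, and put $\hat\varphi=\varphi_\ep$. With $\omega$ fixed, we take $\ep$ so small that $|\hat\varphi-\varphi|\le\omega^2$. Then \eqref{t3} gives
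\begin{equation}\label{hat}
\hat\varphi\ge c\,d^2\,\mathbf 1_{Y(1.5)}-C\omega^2\,\mathbf 1_{Y(1.3)} .
\end{equation}
For small $\ep$, \eqref{t2} gives $P[\tilde g_\ep]\hat\varphi>0$ on the compact set $Y(1.5)$. Outside $Y(1.3)$ we have $\tilde g_\ep=g$ and $\hat\varphi=\varphi$, so there $P[\tilde g_\ep]\hat\varphi\ge c|\hat\varphi|_4$. Consequently, for every $h$ close enough to $\tilde g_\ep$ in $C^4$,
\[
P[h]\hat\varphi\ge0\ \text{ on }Z,\qquad P[h]\hat\varphi>0\ \text{ on }Y(1.5).
\]
This proves (a).

By Lemma \ref{garding} and \eqref{normconv} with $q=2$, the metric $\tilde g_\ep$ satisfies \eqref{H2} with $2c_0$ in place of $c_0$ when $\ep$ is small. In view of this and \eqref{near}, every $h$ close enough to $\tilde g_\ep$ satisfies \eqref{H1} and \eqref{H2}.

Suppose that $u>0$ on $Z$, and that $u^{\frac4{n-4}}h$ has nonpositive $\Lambda$-pinched $Q$-curvature $Q$. Then $\kappa\le-Q\le\Lambda\kappa$ for some $\kappa\ge0$. By \eqref{PB} and (a),
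\begin{equation}\label{pair}
\int(-Q)\,u^p\hat\varphi\,dv_h=-\int u\,P[h]\hat\varphi\,dv_h<0 .
\end{equation}
On the other hand, $P[h]u\le0$, so \eqref{hat} and Lemma \ref{Lp} give
\begin{align*}
\int(-Q)\,u^p\hat\varphi\,dv_h
&\ge\kappa\Big(c\int_{Y(1.5)}d^2u^p-C\Lambda\omega^2\int_{Y(1.3)}u^p\Big)\\
&\ge\kappa\big(c-C\Lambda\omega^{2/3}\big)\int_{Y(1.5)}d^2u^p .
\end{align*}
The constants do not depend on $\omega$. If $\omega$ was chosen with $C\Lambda\omega^{2/3}<c$, the last expression is nonnegative. This contradicts \eqref{pair} and proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Construct $Z$ inside $B$, and choose $\omega$ and $V=a^2$ as in Theorem \ref{obs}. The proof of Theorem \ref{T1} gives a wave $g_\ep$ with potential $V$ and amplitude supported in $\supp a$, which satisfies \eqref{close} for small $\ep$. Take $g'=g_\ep$. The restriction of a $\Lambda$-pinched function to $Z$ is $\Lambda$-pinched, so Theorem \ref{obs}(b) applies.
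\end{proof}

For the main theorem we use the following result of Hang and Yang \cite[Theorem 1.1]{HY1}. \emph{Let $(M^n,h)$ be closed, $n\ge5$, with positive Yamabe constant. If some metric conformal to $h$ has positive $Q$-curvature, then $\ker P[h]=0$ and the Green function of $P[h]$ is positive.}

\begin{proof}[Proof of Theorem \ref{T4}]
Take $g'=g_\ep$ as in the previous proof. By Lemma \ref{wavelem}, $\tilde g_\ep\to g$ and $R[\tilde g_\ep]\to R[g]$ uniformly. Hence, for small $\ep$, the conformal Laplacian of $\tilde g_\ep$ is positive, and $g'$ has positive Yamabe constant. So does every metric $h$ close to $g'$ in $C^4$.

Suppose that a metric conformal to such an $h$ has $\Lambda$-pinched $Q$-curvature. Since $M$ is connected, this $Q$-curvature is identically zero, everywhere negative or everywhere positive. The first two cases are excluded by Theorem \ref{obs}(b). In the third case the Green function of $P[h]$ is positive. The function $\hat\varphi$ of Theorem \ref{obs}(a), extended by zero, must then be positive on all of $M$. But it vanishes outside $Z$, a contradiction.
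\end{proof}

Apart from \eqref{close}, this proof applies to any wave as in Theorem \ref{obs}. We use this to treat hypersurfaces.

\begin{proof}[Proof of Corollary \ref{C5}]
Let $X:S^n\to\R^{n+1}$ be a nonround ellipsoid, close to the unit sphere in $C^2$. Let $g$ be its metric, $\mathbf n$ its inner normal and $\II>0$ its second fundamental form. At a nonumbilic point there is a direction on whose orthogonal complement $\II$ is not a multiple of $g$. Hence on a small ball there is a function $f$ with $df\ne0$ and $\II_0\ne0$, in the notation of Section 2.

Construct $Z$ in this ball, dilating the ellipsoid accordingly, and choose $V=a^2$ as in Theorem \ref{obs}. Put
\[
a_1=\frac{(n-2)\,a}{\sqrt{n-4}\,|\II_0|},\qquad X_\ep=X+\ep^2a_1|df|^{-2}F(f/\ep)\,\mathbf n .
\]
Then $X_\ep\to X$ in $C^{1,\alpha}$. If $\xi$ denotes the coefficient of $\mathbf n$, the induced metric is
\[
g_\ep=g-2\xi\,\II+\xi^2\,\II^2+d\xi\otimes d\xi,
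\]
which converges to $g$ in $C^1$. The second fundamental form is
\[
\II_\ep=\II+a_1G(f/\ep)\,\nu\otimes\nu+O(\ep).
\]
Since $(\nu\otimes\nu)\wedge(\nu\otimes\nu)=0$, the Gauss equation $\Rm[g_\ep]=\frac12\II_\ep\wedge\II_\ep$ shows that $g_\ep$ is a wave with amplitude $a_1\II$. Its potential is $V$.

Choose $G$ with $\min G$ close to $0$, then $\ep$ small, and undo the dilation. The principal curvatures of $X_\ep$ then exceed $1-\delta$. By the proof of Theorem \ref{T4}, no metric $C^4$-close to $g_\ep$ is conformal to one with $\Lambda$-pinched $Q$-curvature. It remains to approximate $X_\ep$ in $C^5$ by a real analytic embedding.
\end{proof}

\begin{remark}\label{neg}
If $g$ is a round metric on $S^n$ and $\omega$ is small, the classes $[g_\ep]$ do contain metrics of negative $Q$-curvature. Indeed, the Green function of $P[g]$ has a positive lower bound. So, for a small fixed $\tau>0$, the solution of $P[g]\psi=V/\int V\,dv_g-\tau$ satisfies $\psi\ge c$. Since $\int V\,dv_g\ge c\,\omega^{-2}$, we get $(P[g]-V)\psi\le-\tau$ for small $\omega$. Corollary \ref{corr} then gives functions $\psi_\ep>0$ with $P[\tilde g_\ep]\psi_\ep<0$.
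\end{remark}

\end{document}
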